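\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Vc}{\mathcal V}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Tc}{\mathcal T}
\newcommand{\SigGOE}{\Sigma^2_{\rm GOE}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\mass}{\operatorname{mass}}
\newcommand{\diag}{\operatorname{diag}}

\title[GOE fluctuations in fixed genus]{GOE fluctuations of energy levels for hyperbolic surfaces of fixed genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a generic closed hyperbolic surface, the energy variance of a smooth count of Laplace eigenvalues is expected to approach that of the Gaussian Orthogonal Ensemble. Previous results of this kind let the genus tend to infinity. We prove the prediction for individual surfaces: every closed hyperbolic surface has a finite cover near which, in moduli space, almost every surface has GOE energy variance, as the height $T$ and the inverse window width $L=o(\sqrt{\log T})$ tend to infinity. The main step is a second moment estimate for those multiplicities in the length spectrum that survive all deformations.
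\end{abstract}
\maketitle

\section{Introduction}

\subsection{Statement of results}
Let $X$ be a closed oriented hyperbolic surface of genus $g$, with Laplace eigenvalues $1/4+r_j^2$. Take a real even function $f$ for which $\widehat f(x)=\frac1{2\pi}\int f(r)e^{-irx}dr$ is smooth and compactly supported. By Selberg's trace formula, the count $\sum_j f(L(r_j-\tau))+f(L(r_j+\tau))$ differs from its Weyl term by
\begin{equation}\label{trace}
\widetilde N_{L,\tau}(X)=\frac2L\sum_{\gamma}\sum_{k\ge1}\frac{\ell_\gamma}{\sinh(k\ell_\gamma/2)}\widehat f\Big(\frac{k\ell_\gamma}L\Big)\cos(\tau k\ell_\gamma).
\end{equation}
Here and below, $\gamma$ runs over primitive unoriented closed geodesics. Fix an even probability density $\omega$ whose Fourier transform is smooth and supported in $[-1,1]$, and put
\[
\E_T[F]=\frac1T\int F(\tau)\,\omega\Big(\frac\tau T\Big)d\tau,\qquad
\Vc_{T,L}(X)=\E_T\Big[\big(\widetilde N_{L,\tau}-\E_T\widetilde N_{L,\tau}\big)^2\Big].
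\]
Berry's theory \cite{Berry} predicts that for a fixed generic $X$ of genus at least three, $\Vc_{T,L}(X)$ tends to
\[
\SigGOE(f)=2\int_{-\infty}^\infty|x|\,\widehat f(x)^2dx
\]
as $T,L\to\infty$ with $L=o(T)$. Arithmetic surfaces do not obey this law \cite{LS}.

The known results concern a changing system. Rudnick \cite{R} obtained the GOE value for the Weil--Petersson ensemble variance in large genus. Rudnick and Wigman \cite{RW} obtained it for $\Vc_{T,L}$, in probability, when $g\to\infty$ first and then $T,L\to\infty$ with $L=o(\log T)$. There are analogues for random covers of growing degree \cite{Naud,Maoz,Moy1}, and Moy \cite{Moy2} recently treated random perturbations that depend on the energy. To our knowledge, no single hyperbolic surface was known to satisfy the prediction in any range with $L\to\infty$. Our main result provides sets of positive measure of such surfaces.

\begin{thm}\label{main}
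Every closed hyperbolic surface has a finite cover $X_*$, of genus $g$ say, with a neighbourhood $U\subset\mathcal M_g$ having the following property. For almost every $X\in U$ and every $f$ there is $c>0$ such that
\[
\Vc_{T,L}(X)=\SigGOE(f)+O_{X,f}(1/L),\qquad 1\le L\le c\sqrt{\log T}.
\]
\end{thm}

The theorem does not cover all of $\mathcal M_g$: the surface $X_*$ is a long cyclic cover of a cover with large systole. The range of $L$ is also far smaller than the conjectured one.

The obstacle in fixed genus is that the length spectrum is never simple. Call two distinct geodesics \emph{twins} if they have the same length for every hyperbolic metric. Twin classes can be arbitrarily large \cite{Hor,Ran}; see also \cite{GR}. Each class enters $\Vc_{T,L}$ with the square of its size. So it is not enough to know that most geodesics have no twin, since a sparse set of large classes could dominate. We control the whole second moment.

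\begin{thm}\label{twins}
For every $X\in U$, the number of pairs of twins of length at most $\Lambda$ is $O_X\big(\exp(\Lambda-\Lambda^{0.9})\big)$.
\end{thm}

\subsection{Method of proof}
Twins have the same trace, up to sign, in every $\mathrm{SL}_2$ representation. We use families of representations over a non-archimedean field, depending on a parameter $z$. A geodesic then becomes a path in a tree. We show that the zeros of its trace, as a function of $z$, can be attached to places along the geodesic, and that at such a zero the path turns at that place and retraces itself. Hence a zero and the part of the geodesic to the left of its place determine a long part to the right. This is a local form of the inverse spectral principle of Hochstadt and Lieberman \cite{HL}.

The reconstruction is disturbed where many zeros are close together. Geodesics for which this happens often are compressible, in the manner of Ziv and Lempel \cite{ZL}, and therefore rare. The heart of the proof is to show that the resulting ambiguity is smaller than the resulting rarity. The passage from Theorem \ref{twins} to Theorem \ref{main} uses the gap estimate of Dolgopyat and Jakobson \cite{DJ}, which is the source of the restriction on $L$.

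\section{Outline of the proof of the main result}

We construct $U$ in \S\ref{sec:back}. Fix $X\in U$, let $\Lambda$ be large, and consider geodesics of length at most $\Lambda$.

\begin{prop}\label{deficit}
There is a function $\Delta(\gamma)\ge0$ such that for every $y\ge0$:
\begin{enumerate}
\item[(a)] at most $\exp(\Lambda-y+\Lambda^{0.91})$ geodesics have $\Delta\ge y$;
\item[(b)] each twin class has at most $\exp(y/2+\Lambda^{0.91})$ members with $\Delta\le y$.
\end{enumerate}
\end{prop}

\begin{prop}\label{typical}
At most $\exp(\Lambda-\Lambda^{0.95})$ geodesics have a twin.
\end{prop}

The first is proved in \S\S\ref{sec:crowd}--\ref{sec:class} and the second in \S\ref{sec:typical}.

\begin{proof}[Proof of Theorem \ref{twins}]
There are $O(\exp(\Lambda-y/2+2\Lambda^{0.91}))$ pairs in which the larger value of $\Delta$ lies in $[y,y+1)$. Sum this over integers $y\ge\Lambda^{0.92}$. By Propositions \ref{typical} and \ref{deficit}(b), the remaining pairs number at most $\exp(\Lambda-\Lambda^{0.95}+\Lambda^{0.92})$.
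\end{proof}

We use the following theorem of Leininger \cite[Theorem 1.4]{Lei}: twins have the same squared trace in every representation into $\mathrm{SL}_2(\mathbb C)$, and the same intersection number with every simple closed curve.

\section{Background on trees and trace functions}\label{sec:back}

\subsection{The surfaces}
Let $X_0$ be the given surface. Choose a non-separating simple closed geodesic $\alpha$ such that $\pi_1(X_0\setminus\alpha)$ has critical exponent less than $1/20$. To find it, let $\alpha$ approach a minimal lamination whose complementary regions are ideal triangles. The geodesics not crossing $\alpha$ then accumulate only on leaves. These carry no entropy \cite{BS}, and entropy is upper semicontinuous.

Let $X_1\to X_0$ be a finite cover with systole at least $2s$. Let $X_*\to X_1$ be the cyclic cover of degree $2\nu$ dual to a non-separating simple geodesic. We choose $s$ large in terms of $X_0$, then $\nu$ large, and then $U$ so small that the estimates below, which hold for $X_*$, persist on $U$. Until \S\ref{sec:typical}, the constants $Q,C,c$ depend only on $X_0$, and $o_s(1)$ tends to zero as $s\to\infty$. We always take $\Lambda$ large in terms of $X$.

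The preimage of $\alpha$ cuts $X$ into \emph{pieces}. Its lifts to $\mathbb H^2$ are the \emph{walls}, and $\Tc$ is the dual tree. Distinct walls are at distance at least $1/Q$. At most $Qe^r$ walls meet a ball of radius $r$. If the ball is centred in a lifted piece, at most $Qe^{r/20}$ of them bound that piece.

A geodesic crossing $n\ge1$ walls per period gives a periodic path in $\Tc$, which we parametrize with vertices at integer times. The arc of the geodesic corresponding to the vertex $j$ is the $j$-th \emph{letter}; its length is $\ell_j\ge1/Q$. For an interval of times $I$, write $|I|$ for its length and $\ell(I)=\sum_{j\in I}\ell_j$.

Put $\ell_0=s^{1/2}$. A letter is \emph{short} if $\ell_j\le\ell_0$, and \emph{long} otherwise. A \emph{type} is a homotopy class of essential arcs in a piece, with endpoints free on the boundary, which has a representative of length at most $\ell_0$. Each short letter has a type. Two short letters of the same type are at distance at least $s/2$ along the geodesic.

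\subsection{Degenerating representations}
Let $\Bbbk$ be an algebraically closed field of infinite transcendence degree over $\mathbb C$. Let $K=\Bbbk((q^{\mathbb R}))$ be the field of Hahn series, with valuation $v$ and integers $\mathcal O$. Put $\mathbb D=\{z:v(z)>0\}$ and $P=\diag(1,q)$. The valuation of a matrix is the least valuation of its entries. The group $\mathrm{PGL}_2(K)$ acts on the Bruhat--Tits $\mathbb R$-tree.

\begin{lem}\label{model}
For each type $\theta$ and each $z\in\mathbb D$ there are a representation $\pi_1(X)\to\mathrm{PGL}_2(K)$ and an equivariant map $o_z$ from $\Tc$ to the Bruhat--Tits tree, isometric on edges, with the following properties. Along a geodesic path in $\Tc$ there are matrices $W_j\in\mathrm{GL}_2(\mathcal O[[z]])$ such that, if $y<y'$ are non-integers enclosing the vertices $i,\dots,j$, the distance between $o_z(y)$ and $o_z(y')$ is
\begin{equation}\label{dist}
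D_z(y,y')=y'-y-2v\big(\diag(1,q^{i-y})W_iP\cdots PW_j\diag(1,q^{y'-j})\big).
\end{equation}
\begin{enumerate}
\item[(i)] The reduction of $(W_j)_{11}$ has a finite order $\mu_j^\theta$ at $z=0$, and the image path can turn back at $j$ only if $\mu_j^\theta>0$. For a short letter, $\mu_j^\theta$ is $1$ if its type is $\theta$ and $0$ otherwise. If the two walls at $j$ are at distance at most $\ell$, then $\sum_\theta\mu_j^\theta\le Q(1+\ell)$.
\item[(ii)] Among the edges at a vertex whose walls pass within $10\ell_0$ of a given point, two are sent in the same direction only if their walls are joined by a lift of $\theta$.
\item[(iii)] The function $\Phi_\gamma^\theta=\tr(W_1P\cdots W_nP)$ has $\sum_j\mu_j^\theta$ zeros in $\mathbb D$. Twins have the same $n$ and the same zeros.
\end{enumerate}
\end{lem}

\begin{proof}
Regard the boundary curves of the pieces as punctures, and lift an ideal triangulation from $X_0\setminus\alpha$. We use Penner's coordinates \cite{Pen}. Nonzero parameters on the edges determine a representation of each piece with unipotent boundary holonomy, and a fixed vector $\pm p$ for each boundary line. For an arc joining two boundary lines, $\pm\det(p,p')$ is a Laurent polynomial in the parameters with positive coefficients. Its numerator has degree at most one more than the number of edges crossed. In a basis beginning with $p$, the boundary holonomy is a translation by $h$, a sum of monomials indexed by the corners at that puncture.

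Glue the pieces along each curve by the matrix
\[
\begin{pmatrix}\epsilon h&1\\0&\epsilon h'\end{pmatrix}
=\begin{pmatrix}1&0\\\epsilon h'&1\end{pmatrix}
\begin{pmatrix}1&0\\0&\epsilon^2\end{pmatrix}
\begin{pmatrix}\epsilon h&1\\-hh'&0\end{pmatrix},
\]
where $h,h'$ are the suitably signed translations on the two sides. With an independent $\epsilon$ for each curve, this is an irreducible family of $\mathrm{PGL}_2(\mathbb C)$ representations. It contains the discrete faithful plumbing representations \cite{Kra}. These lift to $\mathrm{SL}_2(\mathbb C)$ \cite{Cul}, and so the whole family does. Hence twins have the same $\tr^2/\det$ identically in the parameters.

Given $\theta$, flip it if it is an edge of the triangulation. The numerator of its determinant is then an irreducible polynomial that is not a monomial. Take a generic $\Bbbk$-point of its zero set, add $z$ to a coordinate on which it depends, and put every $\epsilon$ equal to $q^{1/2}$. The translations $h$ do not vanish at $z=0$, because each boundary curve has length at least $s$ and so meets edges far from $\theta$.

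Send each vertex to the standard lattice of its piece, and absorb the outer factors of the gluing matrices into the $W_j$. This gives \eqref{dist}. An edge leaves a vertex in the direction given by the reduction of its vector $p$, and $(W_j)_{11}$ reduces to a unit times $\det(p,p')$.

Since $\ell_0$ is much smaller than $s$, the walls of a lifted piece within $O(\ell_0)$ of a point are vertices of an ideal polygon whose edges are distinct in $X$. At $z=0$ their vectors are therefore generic, subject at most to the one equation $\det(p,p')=0$ for the ends of a lift of $\theta$. This proves (ii) and the statement on short letters.

Types that are not edges give distinct irreducible factors of the numerator for the letter $j$, so their total multiplicity is at most its degree. For a flipped edge, the multiplicity is at most the degree in one side of the flipped quadrilateral. That degree is bounded by a constant times the number of passages of the arc through the adjacent triangles. Summing gives the bound in (i).

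Finally, $\Phi^\theta_\gamma$ reduces to $\prod_j(W_j)_{11}$, and the determinant of the holonomy is $q^n$ times a unit. This gives (iii).
\end{proof}

For an interval $I$ with vertices $i,\dots,j$, let $a_I(z)$ be the $(1,1)$ entry of $W_iP\cdots PW_j$. It depends on a choice of bases along the edges, which we fix once and for all. (For the trace we choose them periodically. What follows holds for either choice.)

\subsection{Localization of the zeros}
Fix $\theta$ and $\gamma$. The disc $B=B(\xi,d)=\{z:v(z-\xi)\ge d\}\subset\mathbb D$ has \emph{depth} $d$. Let $v_B$ denote the minimum of the valuation on $B$, and let $D_B=\max_{z\in B}D_z$. These are attained at a generic point of $B$.

The \emph{$B$-blocks} are the components of the union of all intervals $[y,y']$ with $y<y'$ and $D_B(y,y')=0$. A non-integer time outside the blocks is a \emph{$B$-cut}. As $B$ shrinks, $D_B$ decreases, so the blocks grow.

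\begin{lem}\label{units}
The zeros of $\Phi_\gamma^\theta$ can be distributed among the letters, $\mu_j^\theta$ of them to the letter $j$, so that the following holds. Call a letter together with one of its zeros a \emph{unit} $u=(j_u,\xi_u)$ of type $\theta$. Extend the units periodically, and for $B=B(\xi,d)$ put
\[
\mass_B(I)=\sum_{j_u\in I}\min\big(d,v(\xi-\xi_u)\big).
\]
\begin{enumerate}
\item[(a)] If $I=[y,y']$ joins two $B$-cuts, then $D_B(y,y')=|I|-2\mass_B(I)$. The number of zeros of $a_I$ in $B$ equals the number of units with $j_u\in I$ and $\xi_u\in B$. If there are none, then $D_z(y,y')=D_B(y,y')$ for all $z\in B$.
\item[(b)] If a period has mass less than $n/3$, then cuts exist, and every block $\beta$ satisfies $2\mass_B(\beta)\le|\beta|\le3\mass_B(\beta)$.
\item[(c)] Suppose that $\mass_B([y-r',y+r'])\le\kappa r'$ for all $r'\ge r$, where $\kappa\le1/100$. Then the blocks meeting $[y-r,y+r]$ have total length at most $6\kappa r$.
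\end{enumerate}
\end{lem}

\begin{proof}
Let $I=[y,y']$ join two cuts. Moving $y$ or $y'$ slightly changes $D_B$ at unit rate, so it does not change the valuation of the matrix in \eqref{dist}. Moving them inwards lowers the valuation of every entry other than $a_I$. Therefore $a_I$ strictly dominates the other entries, and
\[
2v_B(a_I)=|I|-D_B(y,y').
\]
It follows that $a_{I\cup I'}=a_Ia_{I'}$ for adjacent such intervals, and $\Phi^\theta_\gamma=a_I$ when $I$ is a period, in each case up to terms of larger $v_B$. By Rouch\'e's theorem, the numbers of zeros in $B$, and in each maximal open subdisc of $B$, are additive over such intervals.

Start with $\mu_j^\theta$ tokens at the letter $j$. At very small depth every edge contains a cut, and $a_{\{j\}}$ has $\mu_j^\theta$ zeros. Now increase the depth in all directions, keeping the following property: between consecutive edges that contain $B$-cuts, the number of tokens assigned to $B$ is the number of zeros in $B$ of the corresponding $a_I$. When intervals merge, this persists by additivity. When the zeros in $B$ separate into subdiscs, divide the tokens of each interval accordingly. Once no cuts remain, match the tokens of $B$ arbitrarily with the zeros of $\Phi_\gamma^\theta$ in $B$. Only finitely many such events occur.

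This gives the count in (a), for $B$ and for all larger discs. Jensen's formula then gives $v_B(a_I)=\mass_B(I)$. If $a_I$ has no zero in $B$, then $D_B\ge D_z\ge|I|-2v(a_I(z))=D_B$ for $z\in B$.

For (b), Jensen's formula shows that the generic translation length is $n-2M$, where $M$ is the mass of a period. So the path moves backwards along the axis for a time at most $M$ per period, and covers a length at least $n-3M$ of the axis exactly once. This gives cuts. Similarly, the geodesic joining the ends of a block $\beta$ has length $|\beta|-2\mass_B(\beta)$. All of it is also traversed backwards, so its length is at most $\mass_B(\beta)$.

For (c), a block $\beta$ meeting the interval satisfies $|\beta|\le3\kappa(r+|\beta|)$. Hence all such blocks lie in $[y-2r,y+2r]$, and (b) applies.
\end{proof}

We fix such a distribution for each $\gamma$ and $\theta$. The next lemma says that the path retraces itself after a unit.

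\begin{lem}\label{retrace}
Let $B=B(\xi_u,d)\subset B_0$ be discs. Let $y_-<w_-<j_u<w_+<y_+$, where $y_\pm$ are $B$-cuts and $w_\pm$ are $B_0$-cuts. Suppose that no unit in $[y_-,w_-]\cup[w_+,y_+]$ has its zero in $B_0$. Then for all $z\in B$ and all $B_0$-cuts $y<y'$ in $[w_+,w_-+d]$,
\[
D_z(y_-,y')=D_z(y_-,y)-D_{B_0}(y,y').
\]
\end{lem}

\begin{proof}
Between $B_0$-cuts in either of the two outer intervals we have $D_z=D_{B_0}$, by Lemma \ref{units}(a), and this distance is additive. The unit $u$ has mass $d$, so
\[
D_z(y_-,y_+)\le D_z(y_-,w_-)+D_z(w_+,y_+)+(w_+-w_-)-2d.
\]
Hence the geodesics from $o_z(w_+)$ to $o_z(y_-)$ and to $o_z(y_+)$ share an initial segment of length at least $d-(w_+-w_-)$. The points $o_z(y)$ and $o_z(y')$ lie on this segment, in this order.
\end{proof}

\section{Geodesics with crowded zeros are rare}\label{sec:crowd}

\subsection{Descriptions}
We count geodesics by describing them in a prefix code. Cost is measured in natural units, so at most $e^y$ objects have a description of cost at most $y$. We describe one period from left to right. After each step we record the last wall crossed, and the crossing point to within distance $1$. Starting and closing up cost $O_X(\log\Lambda)$. There are three kinds of step.

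\smallskip
\noindent\emph{Spelling.} One letter costs $\ell_j/10+C$, since the next wall is one of $Ce^{\ell_j/20}$.

\noindent\emph{A free stretch.} Any $m$ letters of total length $r$ cost $r+C\log(\ell_0m)$. Indeed, the last wall is one of $Ce^r$, and it determines the path in $\Tc$. If $r>\ell_0m$, spell the letters instead.

\noindent\emph{A retraced stretch.} Suppose that $\theta$, $z$ and an earlier vertex $a$ are known. Suppose that $m$ consecutive letters $j$ are short, and that each edge $(j,j+1)$ starts towards $o_z(a)$. Then these letters cost
\[
C\log(\ell_0m)+Cm/\ell_0 .
\]
Indeed, each crossing point lies within $\ell_0+C$ of the foot of the common perpendicular of the last two walls. So Lemma \ref{model}(ii) determines the next edge, except for a binary choice near a lift of $\theta$. Such choices are at distance at least $s/2$ from each other.

\smallskip
Geodesics with $n<\Lambda^{0.7}$, including those with $n=0$, number at most $e^{\Lambda/5}$. We set $\Delta=\Lambda/2$ for them, which is consistent with Proposition \ref{deficit}. From now on $n\ge\Lambda^{0.7}$, and $E$ denotes any quantity of size $\Lambda^{0.9+o(1)}$.

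\subsection{Crowded units}
Define the scales
\[
x_0=s^{1/100},\qquad x_{i+1}=\exp(\log^2x_i),
\]
and let $S$ be the first index with $x_S\ge\log^3\Lambda$. Then $x_S=\Lambda^{o(1)}$. Let $0<x_{-1}<1/x_0$ be smaller than every $v(\xi_u)$. Put
\[
k_i=\Lambda^{1/10}x_{i+1}^3\quad(-1\le i<S),\qquad k=k_{S-1}.
\]
Two units of the same type are in the same \emph{$i$-class} if $v(\xi_u-\xi_{u'})\ge x_i$. Thus the $(-1)$-classes are the types. We also give each long letter $\lceil\ell_j\rceil$ \emph{dummy units}, which together form one more $(-1)$-class. For $B=B(\xi_u,x_i)$,
\begin{equation}\label{masses}
\mass_B(I)\le\sum_{-1\le p<i}x_{p+1}\,\#\{\text{units in $I$ of the $p$-class of }u\}.
\end{equation}

A unit is \emph{ordinary} if there is no long letter within $s^{1/4}$ letters of it. An ordinary unit is at least $s^{1/4}$ letters away from every other unit of its type. Each long letter $j$ accounts for at most $C\ell_j$ units that are not ordinary.

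An $i$-class, with $i<S$, is \emph{dense} on an interval $I\subset\mathbb R/n\mathbb Z$ if $|I|\ge k_i$ and it has at least $|I|/x_{i+1}^2$ units in $I$. Let $\Sc$ be the set of units $u$, in one period, such that
\begin{itemize}
\item one of the classes of $u$ is dense on an interval containing $j_u$, or
\item the $S$-class of $u$ has a unit at cyclic distance at least $k$ from $j_u$.
\end{itemize}

\begin{prop}\label{rare}
The geodesic $\gamma$ has a description of cost at most $\Lambda-c|\Sc|+E$.
\end{prop}

\begin{proof}
We select disjoint parts of $\gamma$ that account for a fixed proportion of $\Sc$. On each we shall \emph{gain} a fixed proportion of its length, compared with a cost equal to that length.

The \emph{level} of $u\in\Sc$ is the least $i$ for which its $i$-class is dense on an interval containing $j_u$, or $S$ if there is none. Let $U_i$ be the union of the intervals on which some $i$-class is dense. A finite family of intervals has a subfamily with the same union and overlap at most two. Hence $|U_i|\le2x_{i+1}^2|\Sc|$.

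\emph{Level $-1$.} On an interval where a type is dense, less than $1/20$ of its units are ordinary. So at most $|\Sc|/10$ units of level $-1$ are ordinary. The others are accounted for by long letters within $s^{1/4}$ of $U_{-1}$. Spelling such a letter gains $\ell_j/2$.

\emph{Finding a point of the disc.} Let $u$ have type $\theta$ and level $i\ge0$. Let $B=B(\xi_u,x_i)$, and let $\beta$ be the $B$-block containing $j_u$. By \eqref{masses} and Lemma \ref{units}, we have $2x_i\le|\beta|<k_{i-1}$, and every $B$-block is shorter than $n/100$. Say that $\beta$ is \emph{referenced} if, knowing $\theta$ and the letters before $\beta$, we can specify a point of $B$ at cost $C|\beta|^{1/2}$. Any earlier $B$-block containing a unit of the class supplies a point of $B$, as a zero of its function $a_I$.

Suppose that $i<S$, and that the class is dense on $I\ni j_u$. Let the weight of an interval be its length plus its number of units of type $\theta$. Then $I$ has weight at most $2|I|$. List the $B$-blocks that contain units of the class in $I$. Leave out at most four, at the beginning of $I$ or next to the starting point of $\gamma$. Any other block $\beta$ is referenced, unless the interval from the start of its predecessor to $\beta$ has weight above $\exp(|\beta|^{1/2})$. So the number of units of level $i$ in unreferenced blocks is at most
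\[
4k_{i-1}+4|I|\sup_{y\ge x_i}ye^{-\sqrt y}\le|I|\,x_{i+1}^{-5/2}.
\]
Summing over intervals, classes and levels, we lose at most $|\Sc|/10$ units.

If $i=S$, the distant unit of the class lies in another block. Choose the starting point so that, for $9/10$ of the units of level $S$, it lies in neither block. Choose the orientation so that, for half of these, the other block comes first. Their blocks are referenced, since $\log\Lambda\le x_S^{1/3}$.

\emph{The gain on a referenced block.} If $\ell(\beta)\ge Q_1|\beta|$ for a large constant $Q_1$, spell all its letters. Otherwise let $z\in B$ be the specified point, and let $a$ be the vertex preceding $\beta$. The images of the two ends of $\beta$ are at distance at most $|\beta|/3$. So $D_z(a,\cdot)$ decreases for a time at least $|\beta|/3$ within $\beta$.

It can begin to decrease only at a letter that is long or of type $\theta$, and $\beta$ has at most $C(1+|\beta|/\ell_0)$ such letters. Hence at least $|\beta|/4$ letters lie in $C(1+|\beta|/\ell_0)$ retraced stretches. Describe the rest of $\beta$ by free stretches. The type $\theta$ is needed only after the first letter $j$ of $\beta$ with $\mu_j^\theta>0$, and it then costs $\log(Q(1+\ell_j))$. Since $|\beta|\ge x_0$, all the overheads are $o_s(1)|\beta|$. In both cases we gain $c\,\ell(\beta)$, and $\beta$ contains at most $C\ell(\beta)$ units.

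\emph{Assembling the parts.} One of the three ranges $i=-1$, $0\le i<S$ and $i=S$ gives parts accounting for $c|\Sc|$ units. Pass to a disjoint subfamily accounting for half of them, and describe the gaps by free stretches.

Consider a gap of $m$ letters that precedes a part of level $i<S$ and lies within $s^{1/4}$ of $U_i$. Its overhead is at most $C\log(\ell_0x_{i+1}^3)+Cm/x_{i+1}^3$. The first term is $o_s(1)$ times the gain on that part, and the second terms add up to $o_s(1)|\Sc|$. Before a part of level $S$, the overhead $O(\log\Lambda)$ is negligible compared with the gain. There are at most $E$ other gaps, because the components of $U_i$ have length at least $\Lambda^{1/10}$.
\end{proof}

\section{Reconstruction from the zeros: Proof of Proposition \ref{deficit}}\label{sec:class}

We now describe $\gamma$ within its twin class. The zeros of all the $\Phi^\theta_\gamma$ are then known, and pointing to one costs $O_X(\log\Lambda)$.

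\begin{prop}\label{cond}
There is $\sigma=\sigma(\gamma)\ge0$ such that $\gamma$ has a description within its twin class of cost at most
\[
\sigma/10+o_s(1)|\Sc|+E,
\]
and a description, not using the class, of cost at most
\[
\Lambda-9\sigma/10+o_s(1)|\Sc|+E.
\]
\end{prop}

Here $\sigma$ will be the total length of the spelled letters. We begin by spelling the first $3\Lambda^{0.65}$ letters.

\subsection{Regular cells}
Divide the period into \emph{chunks} of $R\asymp\Lambda^{1/2}$ letters, and divide these into \emph{cells} of $k$ letters, rounding as necessary. A unit is \emph{good} if its letter is short and it is not in $\Sc$. A good unit is \emph{clear} for a cell if, for each $i<S$, its $i$-class has fewer than $|I|x_{i+1}^{-3/2}$ units in every interval $I$ of length at least $k$ that meets the cell.

The \emph{source} of a cell is the chunk two places before its own. The cell is \emph{regular} if:
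\begin{itemize}
\item its source has at least $R/2$ good units;
\item at least $9/10$ of these are clear for the cell;
\item the long letters within $2k$ of the cell have total length at most $k$.
\end{itemize}
Let $\Bc$ be the union of the other cells. We claim that
\begin{equation}\label{bad}
|\Bc|\le C|\Sc|+O(R).
\end{equation}
If the first condition fails, the source contains $R/4$ units of $\Sc$. If the third fails, there are $k$ dummy units of $\Sc$ near the cell. For the second, consider an $i$-class with $N$ units in $\Sc$. It violates the bound in the definition of clearness for cells of total length at most $6x_{i+1}^{3/2}N$. It contains a proportion at most $2/x_{i+1}^2$ of the good units of any source that satisfies the first condition. Summing over classes and levels, and using Markov's inequality, gives \eqref{bad}.

For each source of a regular cell, choose a list $J$ of $\lfloor\Lambda^{1/4}\rfloor$ of its good units at random. By Chernoff's bound, we can arrange that:
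\begin{itemize}
\item at least $2/3$ of $J$ is clear for each regular cell with this source;
\item each $i$-class with $i<S$ has at most $4|J|/x_{i+1}^2$ members of $J$;
\item each $S$-class has at most $\log^2\Lambda$ members of $J$.
\end{itemize}
For the last point, note that the $S$-class of a good unit has at most $2k$ units. Consequently, for every type $\theta$ and every $\zeta\in\mathbb D$,
\begin{equation}\label{potential}
\sum_{u\in J\text{ of type }\theta}\min\big(k,v(\xi_u-\zeta)\big)\le C|J|/x_0.
\end{equation}

For $u\in J$ put $B_0=B(\xi_u,x_S)$ and $B=B(\xi_u,10R)$. On an interval $I\ni j_u$ with $k\le|I|\le n$, these discs have mass at most $C|I|/x_0$ and $C|I|/x_0+20kR$ respectively. By Lemma \ref{units}(c), there are $B_0$-cuts $w_\pm$ at distance between $k$ and $2k$ from $j_u$. There are also $B$-cuts $y_\pm$ at distance between $\Lambda^{0.65}$ and $2\Lambda^{0.65}$. Since $u\notin\Sc$, Lemma \ref{retrace} applies. Put $a_u=\lfloor y_-\rfloor$.

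Suppose that $u$ is clear for a regular cell containing $t$. By \eqref{masses}, the $B_0$-mass near $t$ has density at most $Cx_0^{-1/2}$ at all scales above $k$. So there are $B_0$-cuts within $Ckx_0^{-1/2}$ of $t$ and of $t+k$, and Lemma \ref{retrace} gives
\begin{equation}\label{test}
D_{\xi_u}(a_u,t+k)\le D_{\xi_u}(a_u,t)-0.9k.
\end{equation}
We include in the description the list of regular cells, and the type, zero and vertex $a_u$ of every member of every $J$. This costs $E$.

\begin{lem}\label{exact}
These data and the preceding letters determine each letter of a regular cell.
\end{lem}

\begin{proof}
Suppose that two geodesics with the same data agree up to the vertex $t$ and leave it along different edges. Their next $k$ edges together form a geodesic path $I$ of length $2k$ in $\Tc$.

Both geodesics satisfy \eqref{test} for at least a third of the $u\in J$. For such $u$, both continuations follow the geodesic from $o_{\xi_u}(t)$ to $o_{\xi_u}(a_u)$ for a distance $0.9k$. So their endpoints are at distance at most $0.2k$, and \eqref{dist} gives $v(a_I(\xi_u))\ge0.9k$. That is,
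\[
\sum_\zeta\min\big(k,v(\xi_u-\zeta)\big)\ge0.9k,
\]
where $\zeta$ runs over the zeros of $a_I$ for the type of $u$.

By Lemma \ref{model}(i) and the third condition of regularity, $a_I$ has at most $Ck$ zeros over all types. This includes the new letter at $t$: its two walls are at distance at most $C$ plus the lengths of the letters $t-1$ and $t$ of the two geodesics. Summing over $u$ and using \eqref{potential}, we get $0.3k|J|\le Ck|J|/x_0$. This is false for large $s$.
\end{proof}

\subsection{Irregular cells}
Put $M_i=(\log x_{i+1})^{1/2}$, so that $M_i=M_{i-1}^2$ for $i\ge0$. A unit is \emph{$i$-sparse} if, for every $r\ge x_{i+1}^2$, at most $M_ir/x_{i+1}^2$ units of its $i$-class lie within distance $r$ of it.

Call a short letter \emph{usable}, with \emph{index} $i\in[0,S]$, if its unit is $p$-sparse for all $p<i$ and one of the following holds:
\begin{itemize}
\item $i=S$;
\item some unit of its $i$-class lies to its left, at distance between $x_i^2$ and $x_{i+1}^2$.
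\end{itemize}

\begin{lem}\label{usable}
All but $o_s(1)|\Sc|+O(R)$ letters of $\Bc$ are usable.
\end{lem}

\begin{proof}
Let $N$ count the units, dummy or not, that are in $\Sc$ or within $k$ of $\Bc$. Dummy units outside $\Sc$ have density less than one in each cell, so $N\le C|\Sc|+O(R)$. At most $Cs^{-1/4}N$ letters of $\Bc$ are long or have a long letter within $s^{1/4}$.

Consider any other unusable letter, and let $i$ be the first level at which its unit is not sparse. An interval of some radius $r\ge x_{i+1}^2$ around it contains more than $M_ir/x_{i+1}^2$ units of its class. These units are counted by $N$: either $r\le k$, or the class is dense on the interval. In each class, Vitali's lemma gives disjoint such intervals whose triples cover the letters in question.

If $i=-1$, then $r\ge s^{1/4}$, and a triple contains at most $Crs^{-1/4}$ ordinary units of the type. This gives at most $Cx_0^2s^{-1/4}N$ letters.

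If $i\ge0$, two of the letters in question that are in the same class and within $x_{i+1}^2$ of each other must be within $x_i^2$, since otherwise the later one is usable. By $(i-1)$-sparseness, an interval of length $x_{i+1}^2$ therefore contains at most $M_{i-1}$ of them. This gives at most $CNM_{i-1}/M_i=CN/M_{i-1}$ letters. Finally, $\sum_i1/M_{i-1}=o_s(1)$.
\end{proof}

\begin{lem}\label{run}
Let $j$ be a usable letter of index $i$. There is $d\in[x_i^{1/2},x_i]$ such that the next $\lfloor d/2\rfloor$ letters can be described by spelling and retracing. The cost is at most a tenth of the length spelled, plus $o_s(1)d$, plus $C\log s$ for each long letter.
\end{lem}

\begin{proof}
Let $u$ be the unit at $j$, and put $M=M_{i-1}$. At most $M$ units of its $(i-1)$-class lie within $x_i^2$ of $j$. The interval $[x_i^{1/2},x_i]$ contains more than $M$ disjoint ranges $[d/M^2,dM^2]$, because $\log x_i=M^2$. Choose $d$ so that none of these units has its distance from $j$ in this range.

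Put $B=B(\xi_u,d)$ and $B_0=B(\xi_u,x_{i-1})$. For $r\ge d/M^2$, sparseness bounds the masses of $[j-r,j+r]$ by
\[
\mass_{B_0}\le x_0^{-1/2}r,\qquad \mass_B\le x_0^{-1/2}r+dM\max(1,r/x_i^2).
\]
By Lemma \ref{units}(c), there are $B_0$-cuts $w_\pm$ at distance between $d/M^2$ and $2d/M^2$ from $j$. There are $B$-cuts $y_\pm$ at distance between $200Md$ and $400Md$. So Lemma \ref{retrace} applies.

The $B_0$-blocks meeting $[j,j+d]$ have total length at most $Cdx_0^{-1/2}$. Each contains a unit of the type of $u$, so there are at most $dx_0^{-1/3}$ of them. Every other edge in $[w_+,j+d/2]$ moves towards $o_z(\lfloor y_-\rfloor)$, for every $z\in B$.

Spell the letters before $w_+$, the long letters, and the letters whose outgoing edge meets a block. The rest form at most $Cdx_0^{-1/3}$ retraced stretches, plus one for each long letter. As $\log m\le\log s+m/s$, their cost is within the stated bound.

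It remains to specify a point $z\in B$. If $i=S$, we point to $\xi_u$, at cost $O_X(\log\Lambda)=o_s(1)d$. If $i<S$, there is a $B$-cut $y$ at distance between $x_{i+1}^2$ and $2x_{i+1}^2$ to the left of $j$. The interval $I=[y,y_-]$ is already known, and it contains a unit of the $i$-class of $u$. So $a_I$ has a zero in $B$. By $(-1)$-sparseness it has at most $x_{i+1}^2$ zeros in all. Specifying $I$ and this zero costs $C\log x_{i+1}=o_s(1)d$.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Proposition \ref{cond}]
On regular cells use Lemma \ref{exact}. In $\Bc$, spell one letter, apply Lemma \ref{run} if it is usable, and repeat. The runs have at most $2|\Bc|$ letters in total, and they contain at most $C(|\Sc|+R)/\ell_0$ long letters. With \eqref{bad} and Lemma \ref{usable}, this gives the first description.

For the second, keep the spelled letters. Replace each retraced stretch, and each maximal remaining part of the regular cells, by a free stretch. The overheads satisfy the same bounds.
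\end{proof}

\begin{proof}[Proof of Proposition \ref{deficit}]
Let $c$ be the constant in Proposition \ref{rare}. Choose $s$ so large that the factors $o_s(1)$ in Proposition \ref{cond} are at most $\varepsilon=c/10$. Put
\[
\Delta(\gamma)=\max\big(c|\Sc|,\ 9\sigma/10-\varepsilon|\Sc|\big).
\]
Then $\gamma$ has a description of cost at most $\Lambda-\Delta+E$, which gives (a). Within its twin class it has one of cost at most
\[
(\Delta+\varepsilon|\Sc|)/9+\varepsilon|\Sc|+E\le\Delta/2+E,
\]
which gives (b).
\end{proof}

\section{Typical geodesics have no twin: Proof of Proposition \ref{typical}}\label{sec:typical}

Constants may now depend on $X$. Two lifts $c_1,c_2$ of the curve defining the cyclic cover divide $X$ into homeomorphic halves $Y,Y'$. In the two end copies of $X_1$ in $Y$, choose five disjoint simple geodesic arcs orthogonal to $\partial Y$. We choose them so that they meet both $c_1$ and $c_2$ and do not disconnect $Y$. They give a splitting
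\[
F=\pi_1(Y)=G*\langle b_1,\dots,b_5\rangle .
\]
A test function supported on the middle copies shows that the bottom of the spectrum of $G\backslash\mathbb H^2$ is $O_{X_1}(1/\nu)$. By \cite{Sul}, we can therefore choose $\nu$ so that $G$ has critical exponent $\delta>1-10^{-4}$.

Let $\rho=10\log\Lambda$. Let $\mathcal W$ be the set of elements of $G$ whose displacement lies in $[\rho-C,\rho]$, so that $|\mathcal W|\gg e^{\delta\rho}$. A \emph{cluster} is a word
\[
b_1w_1b_2w_2b_3w_3b_4w_4b_5,\qquad w_i\in\mathcal W.
\]
Its four subwords $b_iw_ib_{i+1}$ are its \emph{markers}.

\begin{lem}\label{cluster}
Suppose that a cyclic word $W\in F$ contains a cluster, each of whose markers occurs only once in $W$ and $W^{-1}$ together. If $\tr^2W'=\tr^2W$ for all representations $F\to\mathrm{SL}_2(\mathbb C)$, then $W'$ is conjugate to $W^{\pm1}$.
\end{lem}

\begin{proof}
Represent $G$ faithfully as a Schottky group, and take ten generic vectors $p_i^\pm$. Send $b_i$, projectively, to $A_iPB_i^{-1}$, where $A_i\in\mathrm{SL}_2$ has first column $p_i^+$ and $B_i\in\mathrm{SL}_2$ has second column $p_i^-$. As in \S\ref{sec:back}, the Bass--Serre tree of $F$ maps to the Bruhat--Tits tree. The edges at a vertex go in the directions $gp_i^\pm$, with $g\in G$.

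The trace of $W$ is $\pm q^{-n/2}\tr(W_1P\cdots W_nP)$, where $a_j=(W_j)_{11}$ has the form $\pm\det(p,gp')$. Expanding,
\[
\tr(W_1P\cdots W_nP)=\prod_ja_j+q\sum_j(W_j)_{12}(W_{j+1})_{21}\prod_{l\ne j,j+1}a_l+O(q^2).
\]
(Reading off such leading terms goes back to Horowitz \cite{Hor}.)

The $i$-th marker defines the irreducible hypersurface $Z_i$ on which $p_i^-$ is proportional to $w_ip_{i+1}^+$. The four markers involve disjoint pairs of vectors. The only factor that vanishes on $Z_i$ is that of this marker or its inverse. So the constant term shows that $W'$ has the same $n$ and contains each marker exactly once. The coefficient of $q$ is nonzero on $Z_i\cap Z_{i+1}$ exactly when the two markers are adjacent. Hence, after inverting if necessary, $W'$ contains the whole cluster.

Align the two axes along the cluster, and suppose that $W'\ne W$. Edge stabilizers are trivial, so the axes share a maximal segment $[t_-,t_+]$ of at most $n$ edges.

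Fix $i$, and let $j$ be the position of the $i$-th marker. Move the parameters by $z$, transversally to a generic point of $Z_i$. The common trace has a zero $\xi\in\mathbb D$, at which $W$ and $W'$ are involutions. Each path turns only at this marker, once per period. So both paths satisfy $o_\xi(j+y)=o_\xi(j-y)$ for $0\le y\le n$.

If $t_+-j<j-t_-$, it follows that the two different edges leaving $t_+$ have the same direction on $Z_i$. This forces their vectors to be $p_i^-$ and $p_{i+1}^+$, so it happens for at most one $i$. The same holds at $t_-$. Equality $t_+-j=j-t_-$ also holds for at most one $i$. As there are four markers, this is a contradiction.
\end{proof}

\subsection{Folding}
Following Baumslag \cite{Bau}, let $\varphi_N:\pi_1(X)\to F$ be the $N$-th power of the Dehn twist about $c_1\cup c_2$, followed by the retraction that folds $Y'$ onto $Y$. The geodesics that miss $c_1\cup c_2$ have growth exponent less than $1$, so we ignore them. Twins of the other geodesics also cross $c_1\cup c_2$.

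For large $N$, the axis of $\varphi_N\gamma$ in the universal cover of $Y$ stays within a uniformly bounded distance of a broken geodesic. This alternately follows the common perpendicular determined by an arc of $\gamma\setminus(c_1\cup c_2)$, and runs about $N$ turns along a boundary line. The direction of a run tells whether the preceding arc was in $Y$ or in $Y'$, and its exact length gives the twisting of $\gamma$. So two distinct geodesics have images that are not conjugate, even up to inversion, once $N$ is large.

Fix $w_0\in G$ too long to occur between consecutive $b$-letters of a boundary word. Say that $\gamma$ \emph{runs through} a cluster $V$ if a subarc of $\gamma$ in $Y$ crosses the five arcs according to the word $b_1w_0Vw_0b_1$. The lifted arcs corresponding to $V$ then separate the two boundary lines on which this component of $\gamma\cap Y$ ends. Hence $V$ is a subword of $\varphi_N\gamma$.

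\subsection{Counting}
To run through a given cluster, a geodesic only has to cross two specified lifted arcs at distance $4\rho+O(1)$. By the specification property of the geodesic flow, on any unstable horocyclic arc of unit length a proportion
\[
\gg|\mathcal W|^4e^{-4\rho}\gg\Lambda^{-0.004}
\]
of the vectors run through some cluster within time $50\log\Lambda$. We may require the crossings to be uniformly transverse and away from the ends of the arcs, so that all nearby orbits run through the same cluster.

Apply this in successive time windows, and compare with a binomial distribution. The vectors that run through fewer than $\Lambda^{0.96}$ such clusters in time $\Lambda/2$ have Liouville measure at most $\exp(-\Lambda^{0.99})$. The vectors that closely shadow a closed geodesic for one period have measure $\gg e^{-\Lambda}$, and each vector shadows $O(\Lambda)$ closed geodesics. So all but $\exp(\Lambda-\Lambda^{0.98})$ geodesics run through $\Lambda^{0.96}$ disjoint clusters.

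Suppose that such a geodesic $\gamma$ has a twin. By Lemma \ref{cluster}, for large $N$ each of its clusters has a marker $b_iwb_{i+1}$ that occurs a second time in $(\varphi_N\gamma)^{\pm1}$. The word $w$ contains no $b$-letter, so it overlaps the runs along the boundary only by a bounded amount. The second occurrence therefore comes from another subarc of $\gamma$, disjoint from the first up to a bounded overlap. The folded image of this subarc determines $w$ up to boundedly many choices.

Orient $\gamma$ so that this subarc comes first for at least $\Lambda^{0.96}/3$ of the clusters. Describe $\gamma$ by orbit points in $\mathbb H^2$, so that a stretch whose length is known costs that length plus $O(1)$. Each of these words $w$ is specified by the four endpoints of the two subarcs. This costs $4\log\Lambda+O(1)$, in place of its length $10\log\Lambda-O(1)$. So there are at most $\exp(\Lambda-\Lambda^{0.96})$ such $\gamma$. This proves Proposition \ref{typical}.\qed

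\section{GOE fluctuations: Concluding the proof of Theorem \ref{main}}

Dolgopyat and Jakobson \cite[\S5]{DJ} proved that for almost every $X\in\mathcal M_g$ there is a constant $A$ such that any two different lengths $\ell,\ell'$ satisfy
\[
|\ell-\ell'|\gg_X\exp\big(-A\max(\ell,\ell')^2\big).
\]
Length functions are real analytic. So for almost every $X$, two geodesics have the same length only if they are equal or twins. Fix $X\in U$ with both properties, and let $m(\gamma)$ be the size of the twin class of $\gamma$.

Write \eqref{trace} as $\sum_kN_k$, where $N_k$ collects the terms with a given $k$. Only lengths $O_f(L)$ occur. If $1\le L\le c\sqrt{\log T}$ with $c$ small, then these lengths and their nonzero differences all exceed $1/T$. Since $\widehat\omega$ is supported in $[-1,1]$, we get $\E_TN_k=0$ and
\[
\E_T[N_k^2]=\frac2{L^2}\sum_\gamma m(\gamma)\frac{\ell_\gamma^2}{\sinh^2(k\ell_\gamma/2)}\widehat f\Big(\frac{k\ell_\gamma}L\Big)^2 .
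\]

By Theorem \ref{twins}, the series $\sum_\gamma(m(\gamma)-1)\ell_\gamma^2e^{-\ell_\gamma}$ converges. Hence $\E_T[N_k^2]\ll L^{-2}e^{-c'k}$ for $k\ge2$, with $c'>0$. For $k=1$, we may replace $m(\gamma)$ by $1$ with an error $O(L^{-2})$.

The prime geodesic theorem states that there are $\frac12\operatorname{Li}(e^x)+O(e^{(1-\eta)x})$ geodesics $\gamma$ of length at most $x$, for some $\eta>0$. Partial summation gives
\[
\E_T[N_1^2]=\frac4{L^2}\int_0^\infty\ell\,\widehat f(\ell/L)^2d\ell+O(L^{-2})=\SigGOE(f)+O(L^{-2}).
\]
By the triangle inequality in $L^2(\E_T)$, we conclude that $\Vc_{T,L}(X)=\SigGOE(f)+O(1/L)$.\qed

\end{document}
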